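\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,latexsym,theorem}
\theoremstyle{plain}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\A{\mathcal{A}}
\def\M{\mathcal{M}}
\def\O{\mathcal{O}}
\def\U{\mathcal{U}}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\def\si{\sigma}
\def\ord{\mathop{\mathrm{ord}}\nolimits}
\def\trdeg{\mathop{\mathrm{tr.deg}}\nolimits}
\def\ram{\mathrm{ram}}
\def\la{\langle}
\def\ra{\rangle}
\def\wt{\widetilde}
\def\proof{\noindent{\it Proof}. }
\def\qed{\hfill $\Box$\par\medskip}
\title{\bf Finitely Many-Valued Solutions to \\ Algebraic Differential Equations}
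\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The branch points of a finitely many-valued solution to an algebraic differential equation of any order can be removed, up to a set of Nevanlinna density zero, by an algebraic change of the unknown that preserves the order. In order one this goes back to Malmquist. In order two we deduce a complete list: such a solution is an algebraic function of classical functions, of a solution to an inhomogeneous Picard equation, or of one of the first five Painlev\'e transcendents. The proofs use value distribution, auxiliary polynomials, minimal models of foliations and the geometry of spaces of initial conditions.
\end{abstract}

\section{Introduction}\label{sec:intro}

This article asks which {\sl finitely many-valued} functions can satisfy an algebraic differential equation. For the sixth Painlev\'e equation the answer is due to Iwasaki \cite{Iwasaki}: a solution with finitely many branches at a fixed singular point has a convergent Puiseux expansion there, so that a finitely many-valued global solution is algebraic. For a general equation there is a further difficulty. The branch points move, and a function with only two values may have infinitely many of them. We show that, in every order, almost all such branch points have an algebraic origin. In order two we then determine all the functions that occur.

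To state the results we place the singular point at $z=\infty$. Let $K$ be the algebraic closure of $\C(z)$, embedded in the field of convergent Puiseux series at $\infty$, and put $D=d/dz$.

\begin{definition}\label{def:germ}
Following \cite{Iwasaki}, a {\sl finite branch} germ is a meromorphic function of $z^{1/l}$ on $R<|z|<\infty$, for some $l$ and $R$. It is an {\sl algebraic branch} germ if it is also meromorphic in $z^{1/l}$ at $\infty$. Let $\M$ be the field of finite branch germs and $\A$ its algebraic closure. An element $y\in\A$ is an {\sl algebroid} germ, with $[\M(y):\M]$ {\sl branches}. Its {\sl order} is the transcendence degree over $K$ of $K\la y\ra=K(y,Dy,D^2y,\dots)$. We write $\Lambda(y)$ for the algebraic closure of $K\la y\ra$ in $\A$, and call $y$ and $u$ {\sl equivalent} if $\Lambda(y)=\Lambda(u)$.
\end{definition}

\begin{problem}\label{prob:main}
Up to equivalence, what are the algebroid germs of finite order that are not algebraic branch germs?
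\end{problem}

For order one the answer is Malmquist's theorem \cite{Mal1,Mal2}, for which see also \cite{Eremenko}. Such a germ is equivalent to a solution of a {\sl Riccati} or a {\sl Weierstrass} equation
\begin{equation}\label{eqn:RW}
Dw=aw^2+bw+c,\qquad (Dw)^2=a\,(4w^3-g_2w-g_3),
\end{equation}
with $a,b,c\in K$ and $g_2,g_3\in\C$. In particular its movable branch points disappear after an algebraic substitution. Our first theorem extends this last assertion to every order. Here $T(r,u)$ is the Nevanlinna characteristic of $u$, and $N_{\ram}(r,u)$ is the counting function of its branch points.

\begin{theorem}\label{thm:main}
Let $y$ be an algebroid germ of finite order that is not an algebraic branch germ. Let $u$ be a germ equivalent to $y$ with the least possible number of branches. Then
\[
N_{\ram}(r,u)=o(T(r,u))
\]
as $r\to\infty$ outside a set of finite measure.
\end{theorem}

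Our second theorem settles Problem \ref{prob:main} in order two.

\begin{theorem}\label{thm:two}
Let $y$ be an algebroid germ of order two that is not an algebraic branch germ. Then $\Lambda(y)$ is the algebraic closure of the differential field generated over $K$ by one of the following.
\begin{enumerate}
\item[(a)] {\sl Lie type}: a solution of $Dx=\sum a_i\,\xi_i(x)$, where $a_i\in K$ and the $\xi_i$ are holomorphic vector fields on a complex projective surface.
\item[(b)] {\sl Tower type}: a germ $w_1$ of order one and a solution $w_2$ of an equation $(\ref{eqn:RW})$ with coefficients in $\Lambda(w_1)$. Either $w_1$ is an algebraic branch germ, or it can be chosen to satisfy an equation $(\ref{eqn:RW})$ over $K$.
\item[(c)] {\sl Picard type}: a solution $x$ of
\[
\mathcal{L}\int^{x}\frac{dx}{\sqrt{x(x-1)(x-\lambda)}}=\rho\qquad(\lambda\in K-\C,\ \rho\in K),
\]
where $\mathcal{L}$ is the second-order operator in $D$ that annihilates the periods of the integrand.
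\item[(d)] {\sl Painlev\'e type}: a function $q(t(z))$, where $t\in K-\C$ and $q$ solves one of the Painlev\'e equations I--V.
\end{enumerate}
\end{theorem}

Equations of type (a) are classical in the sense of Umemura \cite{Umemura}: they are solved by linear equations, quadratures and abelian functions. The theorem has the following global form.

\begin{corollary}\label{cor:global}
Let $y$ be algebraic over the field of meromorphic functions on the complement of a finite subset of $\P^1$. Suppose that $y$ satisfies an algebraic differential equation of the second order, of any degree. Then $y$ is algebraic, or is equivalent to a solution of $(\ref{eqn:RW})$ over $K$, or is of one of the types {\rm (a)--(d)}. In type {\rm (b)} one can take $w_1$ to satisfy $(\ref{eqn:RW})$ over $K$.
\end{corollary}

The method also applies directly to concrete equations. Shimomura \cite{Shimomura} and Filipuk and Halburd \cite{FH} found equations $D^2y=f(y)$, with $f\in K[y]$ of arbitrary degree, whose movable singularities reached along paths of finite length are all algebraic. The next result limits the cases in which this local finiteness can become global.

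\begin{theorem}\label{thm:poly}
Let $f\in K[y]$ have degree $N\ge2$, and let $y\in\A$ be a solution of $D^\nu y=f(y)$ that is not an algebraic branch germ. Then $y$ has order at most two, and order one if $\nu$ is odd. If $\nu=2$ and $y$ has order two, then $N\in\{2,3,5\}$.
\end{theorem}

The three degrees are realized by Painlev\'e I and II and by square roots of certain solutions of Painlev\'e IV.

\begin{remark}\label{rem:sharp}
In Theorem \ref{thm:main} one cannot ask for finitely many branch points. Put $f=e^z-1$ and $y=\exp(f+\sqrt f)$, a germ of order two. For integers $(a,b)\ne(0,0)$ the function $\exp(af+b\sqrt f)$ grows too fast to lie in $K(\sqrt f)$. By the Kolchin--Ostrowski theorem, the other branch $\exp(f-\sqrt f)$ does not belong to $\Lambda(y)$. Hence $\sqrt f\in\M(u)$ for every $u$ equivalent to $y$, and $u$ branches over all the zeros of $f$. We do not obtain a list like that of Theorem \ref{thm:two} in orders three and higher.
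\end{remark}

The closest earlier results known to us in higher order are these. Halburd and Kecker \cite{HK} treated two-valued solutions of a special class of second-order equations. Halburd \cite{Halburd} gave necessary conditions for all solutions of certain second-order equations to be algebroid. Guillot \cite{Guillot}, continuing work with Rebelo \cite{GR}, classified {\sl autonomous} vector fields on surfaces that have a Zariski dense {\sl single-valued} solution. Theorem \ref{thm:two} allows both branching and dependence on $z$, and the latter brings in types (c) and (d).

The argument has three parts.
\begin{enumerate}
\item {\sl Formal part}: From any set of branch points of positive density we extract one generic Puiseux expansion. For a germ of order $n$ it depends on at most $n-1$ parameters besides the position of the branch point. Its coefficients are controlled by the classical recursion for formal solutions (see \cite{Mahler}).
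\item {\sl Algebraic part}: Two branches that meet at those points therefore lie on a formal variety of dimension at most $n$. An auxiliary polynomial, in the manner of Schneider--Lang and Bost \cite{Bost}, shows that they are equivalent. Taking symmetric functions then lowers the number of branches without raising the order.
\item {\sl Geometric part}: In order two, a solution with few branch points has negligible height with respect to the polar divisor of the equation. The estimate at singular points adapts McQuillan's refined tautological inequality \cite{McQuillan}. As in \cite{GR,Guillot}, the shape of the polar divisor then determines the equation.
\end{enumerate}

The article is organized as follows. In \S\ref{sec:value} we recall value distribution theory and define densities. In \S\ref{sec:generic} the generic expansion is constructed. In \S\ref{sec:dependence} we prove Theorem \ref{thm:main}, and in \S\ref{sec:poly} Theorem \ref{thm:poly}. In \S\ref{sec:polar} the polar divisor is estimated on a minimal model. In \S\ref{sec:case} we go through the possible polar divisors and prove Theorem \ref{thm:two} and Corollary \ref{cor:global}.

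\section{Value Distribution}\label{sec:value}

The group $\Gamma=\mathrm{Gal}(\A/\M)$ fixes $K$ and commutes with $D$. The field of constants of $\A$ is $\C$, and the algebraic branch germs form an algebraically closed differential subfield of $\A$.

Finitely many elements of $\A$ are meromorphic functions on a Riemann surface $\Sigma$ with a proper map $z:\Sigma\to\{|z|>R\}$. Counting and proximity functions are divided by the degree of this map. We use the following standard facts, which go back to Selberg, Valiron and Ullrich; see \cite{NW} and, for coverings of a punctured disk, \cite[\S3]{CDY}.
\begin{enumerate}
\item[(N1)] The counting functions of the zeros and poles of $g\ne0$ are at most $T(r,g)+O(\log r)$. Conjugates under $\Gamma$ have the same characteristic. We have $T(r,g)/\log r\to\infty$ unless $g$ is an algebraic branch germ.
\item[(N2)] A polynomial of degree $m$ in $g_1,\dots,g_l$ over $K$ has characteristic at most $m\sum T(r,g_i)+O(\log r)$. An element algebraic over $K(g_1,\dots,g_l)$ has characteristic $O(\sum T(r,g_i)+\log r)$. Moreover $N_{\ram}(r,g)=O(T(r,g)+\log r)$.
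\item[(N3)] Outside a set of finite measure, $m(r,Dg/g)=O(\log^+T(r,g)+\log r)$, and hence $T(r,Dg)=O(T(r,g)+\log r)$.
\item[(N4)] Let $X$ be a projective $K$-variety whose function field is embedded in $\A$. A $\Q$-Cartier divisor $A$ on $X$ has a height $T_A=m_A+N_A$, defined up to $O(\log r)$. It is additive, compatible with pull-back, and depends only on the linear equivalence class of $A$. If $A$ is effective, then $m_A$ and $N_A$ are bounded below by $-O(\log r)$.
\end{enumerate}
For (N4), spread $X$ out over a complex curve. Vertical divisors contribute $O(\log r)$.

Fix $y\in\A$ that is not an algebraic branch germ. Fix also an ultrafilter $\U$ on $(R,\infty)$ containing the complement of every set of finite measure, and put
\[
[F]=\lim_{\U}F(r)/T(r,y).
\]
Then $[\log r]=0$. For every nonzero $g$ in the field generated by $\Lambda(y)$ and its conjugates, $[T(r,g)]$ is finite and $[m(r,Dg/g)]=0$.

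\begin{definition}\label{def:density}
The {\sl density} of a discrete set $S\subset\Sigma$ is
\[
\mu(S)=\Big[\frac1{\deg z}\sum_{p\in S,\ |z(p)|<r}\log\frac r{|z(p)|}\Big].
\]
A property holds at {\sl almost all} points of $S$ if it fails only on a set of density zero.
\end{definition}

The density is finitely additive and vanishes on finite sets. By (N1), if $g\ne0$ has zeros or poles of order at least $M$ at almost all points of $S$, then
\begin{equation}\label{eqn:fmt}
M\,\mu(S)\le2\,[T(r,g)].
\end{equation}

\section{Generic Expansion}\label{sec:generic}

Let $y$ have finite order $n$, and let $F(y,Dy,\dots,D^ny)=0$ be its irreducible equation over $K$. The separant $F_n=\partial F/\partial(D^ny)$ is a nonzero element of $K\la y\ra$. Let $k\subset K$ be any finite extension of $\C(z)$ containing the coefficients of $F$. For $l$ and $R$ large, the elements of $k$ are meromorphic in $z^{1/l}$ on $R<|z|\le\infty$, and the Galois closure of $\M(y)/\M$ is realized by a Galois covering $\Sigma$ of the Riemann surface of $z^{1/l}$. A nonzero element of $k$ has finitely many zeros and poles on $\Sigma$.

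Let $S\subset\Sigma$ satisfy $0<\mu(S)<\infty$. We pass to a subset of positive density, again called $S$, with two properties. First, all its points have the same ramification index $e$. With a local parameter $s$ such that $s^e=z-z(p)$, the substitution $s\mapsto\zeta s$, $\zeta=e^{2\pi i/e}$, is induced at all of them by the same deck transformation $\si$. We lift $\si$ to $\Gamma$. Second, the orders of $y$ and $F_n$ are bounded on $S$; this is possible by (\ref{eqn:fmt}). Thus
\[
y=\sum_{j\ge-b}a_j(p)s^j\qquad(p\in S)
\]
with $b\ge0$ independent of $p$.

For a field $k'\supset k$, let $D$ act on $k'((s))$ as $(es^{e-1})^{-1}\partial_s$, with field of constants $k'$. The Taylor map
\begin{equation}\label{eqn:taylor}
k\to k[[s]],\qquad c\mapsto\sum_{i\ge0}(D^ic)\,s^{ei}/i!
\end{equation}
commutes with $D$.

\begin{lemma}\label{lem:generic}
There are a subset $S'\subset S$ of positive density, a finitely generated extension $k'$ of $k$, and a differential embedding $\iota:k\la y,\si y\ra\to k'((s))$ extending $(\ref{eqn:taylor})$, with the following properties.
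\begin{enumerate}
\item $\iota(y)=\sum_{j\ge-b}a_js^j$ and $\iota(\si y)=\sum_{j\ge-b}a_j\zeta^js^j$, where the $a_j$ generate $k'$ over $k$.
\item For each $g\ne0$ we have $\ord_pg=\ord_s\iota(g)$ at almost all $p\in S'$.
\item There are constants $J,C\ge0$ and nonzero elements $Q_1,Q_2,\dots$ of the ring $A=k[a_{-b},\dots,a_J]$, each of degree at most $C$ in these generators, such that
\[
\Delta_ja_{J+j}\in A,\qquad \deg(\Delta_ja_{J+j})\le C(j+\delta_j)\qquad(j\ge1),
\]
where $\Delta_j=\prod_{i\le j}Q_i^{\lfloor j/i\rfloor}$ and $\delta_j=\sum_{i\le j}\lfloor j/i\rfloor$.
\end{enumerate}
\end{lemma}

\proof
First regard the $a_j$ as indeterminates. An element of $B_j=k[a_{-b},\dots,a_j]$ can be evaluated at all but finitely many points of $S$. Put $S_{-b-1}=S$. Given $S_{j-1}$, let $\p_j$ be maximal among the ideals of $B_j$ whose zero set in $S_{j-1}$ has positive density, and let $S_j$ be this zero set. By maximality, a polynomial outside $\p_j$ is nonzero at almost all points of $S_j$. It follows that $\p_j$ is prime and that $\p_j\cap B_{j-1}=\p_{j-1}$.

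Let $k'$ be the field of fractions of $\bigcup B_j/\p_j$, and put $\hat y=\sum a_js^j$. Consider a differential polynomial relation between $y$ and $\si y$ over $k$. Each of its Laurent coefficients is a polynomial in the $a_j$ that vanishes at almost all points of $S$, and so lies in some $\p_j$. Thus the formulas in (1) define a homomorphism $\iota$ on the differential $k$-algebra generated by $y$ and $\si y$. Since the order of $F_n$ is bounded on $S$, we have $\iota(F_n)\ne0$.

Put $\theta=s\partial_s$. After multiplication by a power of $s$, the equation becomes $G(y,\theta y,\dots,\theta^ny)=0$ with $G\in k[[s]][Y_0,\dots,Y_n]$. Let $C=\deg G$ and $G_i=\partial G/\partial Y_i$, so that $G_n(\hat y)\ne0$. Let $\nu$ be the least order of the series $G_i(\hat y)$, and put
\[
Q(\lambda)=\sum_i\big(\mbox{coefficient of $s^\nu$ in $G_i(\hat y)$}\big)\lambda^i\ne0 .
\]
Choose $J>|\nu|+bC$ beyond all integer roots of $Q$. Write $\hat y=y_J+s^Jw$, where $y_J$ is the truncation at $s^J$ and $w=\sum_{j\ge1}a_{J+j}s^j$. In the Taylor expansion of $G$ at $y_J$, the linear part is $s^{\nu+J}Q(\theta+J)w$ plus terms with a higher power of $s$. The nonlinear part is divisible by $s^{2J-bC}$, and $2J-bC>\nu+J$. Hence $G(y_J)$ has order greater than $\nu+J$, and the equation takes the form
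\begin{equation}\label{eqn:rec}
Q(\theta+J)\,w=s\,\Phi(w,\theta w,\dots,\theta^nw).
\end{equation}
Here $\Phi$ is a polynomial over $A[[s]]$, and all the elements of $A$ that occur in $Q$ and $\Phi$ have degree at most $C$.

The passage to (\ref{eqn:rec}) used only finitely many relations in $\p_J$. Therefore (\ref{eqn:rec}) also holds for the actual expansions at almost all $p\in S_J$. Put $Q_j=Q(J+j)\ne0$. The equation expresses $Q_ja_{J+j}$ as a polynomial in the preceding coefficients. So $k'$ is the field of fractions of $A$, and every $\p_{J+j}$ vanishes at almost all points of $S_J$. We take $S'=S_J$. If $\iota(g)=0$, then for each $M$ the function $g$ vanishes to order at least $M$ at almost all points of $S'$, and (\ref{eqn:fmt}) gives $g=0$. Thus $\iota$ extends to the field of fractions, and (1) and (2) follow.

By (\ref{eqn:rec}), $Q_ja_{J+j}$ is a sum of terms $c\,a_{J+i_1}\cdots a_{J+i_m}$, where $c\in A$ has degree at most $C$ and $i_1+\dots+i_m\le j-1$. The quotient $\Delta_j/(Q_j\Delta_{i_1}\cdots\Delta_{i_m})$ is a product of at most $\delta_j-\sum\delta_{i_a}$ of the $Q_i$. Assertion (3) follows by induction on $j$.
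\qed

\section{Density Implies Dependence}\label{sec:dependence}

We keep the notation of Lemma \ref{lem:generic} and put $d=\trdeg_kk'$.

\begin{proposition}\label{prop:key}
\mbox{}
\begin{enumerate}
\item $\trdeg_kk\la y,\si y\ra\le d+1$.
\item If $\si y\ne y$, then $d\le n-1$.
\end{enumerate}
In particular $\si y$ is equivalent to $y$.
\end{proposition}

\proof
(1) Suppose that $x_1,\dots,x_{d+2}$ are algebraically independent over $k$, each being a derivative of order at most $n$ of $y$ or $\si y$. Put $c=b+ne$. Then $s^c\iota(x_a)$ is a power series, and its coefficient of $s^j$ is a constant multiple of some $a_i$ with $i\le j$.

Let $W$ be the $k$-vector space of polynomials of degree at most $m$ in the $x_a$, and let $M\ge m$. By Lemma \ref{lem:generic}(3), for $g\in W$ the first $M$ coefficients of $s^{cm}\iota(g)$ lie in
\[
V=\Delta_M^{-1}\{a\in A:\deg a\le C(M+\delta_M)+m\}.
\]
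Since $A$ has Krull dimension $d$ and $\delta_M=O(M\log M)$, we have $\dim_kV=O((M\log M)^d)$.

Let $W_j\subset W$ be defined by $\ord_s(s^{cm}\iota(g))\ge j$. Taking the coefficient of $s^j$ is a $k$-linear map $W_j\to V$ with kernel $W_{j+1}$, because the series (\ref{eqn:taylor}) has constant term $c$. Hence $W_M$ has codimension at most $M\dim V$ in $W$. Take $M=\lceil m^{1+1/(2d+2)}\rceil$. Then $M\dim V=o(m^{d+2})$, whereas $\dim W\ge m^{d+2}/(d+2)!$. For large $m$ there is thus a nonzero $g\in W_M$. It vanishes to order at least $M-cm$ at almost all points of $S'$, so (\ref{eqn:fmt}) and (N2) give
\[
(M-cm)\,\mu(S')\le2m\sum_a[T(r,x_a)].
\]
This is impossible as $m\to\infty$.

(2) Let $\partial_1,\dots,\partial_d$ be a basis of the derivations of $k'$ over $k$, and let $\partial_0$ be a derivation of $k'$ extending $d/dz$ on $k$. Let them act on $k'((s))$ coefficientwise. The derivations $\partial_0-D,\partial_1,\dots,\partial_d$ commute with $D$ and annihilate $\iota(k)$. Applied to $\hat y=\iota(y)$, they give $d+1$ solutions of the linearization of $F=0$ at $\hat y$. This linear equation has order $n$, since $\iota(F_n)\ne0$. It remains to see that the solutions are linearly independent over the constants $k'$. Suppose that
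\[
c_0(\partial_0-D)\hat y+c_1\partial_1\hat y+\dots+c_d\partial_d\hat y=0 .
\]
As $\si y\ne y$, there is a least $j$ with $a_j\ne0$ and $e\nmid j$. The coefficient of $s^{j-e}$ on the left is $-c_0ja_j/e$, so $c_0=0$. Then $\sum c_i\partial_i$ annihilates all the $a_j$, and so it is zero.

Finally, if $\si y\ne y$, then (1) and (2) show that $k\la y,\si y\ra$ has transcendence degree $n$. Since $y$ and $\si y$ both have order $n$, they are equivalent.
\qed

\noindent{\it Proof of Theorem \ref{thm:main}}.
Put $\Lambda=\Lambda(y)=\Lambda(u)$, and let $\Gamma_0\subset\Gamma$ be the stabilizer of $\Lambda$. It contains the stabilizer of $u$. We claim that the two are equal. The $\Gamma_0$-orbit of $u$ is a finite subset of $\Lambda$. Its elementary symmetric functions generate a differential field over $K$, fixed by $\Gamma_0$, over which $u$ is algebraic. By the primitive element theorem of differential algebra \cite{Kolchin}, this field is $K\la u_0\ra$ for some $u_0$. Now $u_0$ is equivalent to $y$ and has at most $[\Gamma:\Gamma_0]$ branches. The claim follows from the minimality of $u$.

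Apply \S\S\ref{sec:value}--\ref{sec:generic} to $u$. Let $S$ be the set of points of $\Sigma$ that lie over ramification points of the Riemann surface of $u$. Its density is finite by (N2). If $[N_{\ram}(r,u)]>0$, the density is positive, and the element $\si$ of \S\ref{sec:generic} satisfies $\si u\ne u$. But Proposition \ref{prop:key} gives $\si\in\Gamma_0$, contrary to the claim.

Hence $[N_{\ram}(r,u)]=0$ for every choice of $\U$. Any set of infinite measure belongs to some such $\U$. So for each $\varepsilon>0$ the set where $N_{\ram}(r,u)>\varepsilon T(r,u)$ has finite measure, and a diagonal argument completes the proof.
\qed

\section{Polynomial Equations}\label{sec:poly}

Proposition \ref{prop:key} can be used without knowing $u$ in advance, as we now illustrate.

\medskip
\noindent{\it Proof of Theorem \ref{thm:poly}}.
Let $a$ be the leading coefficient of $f$. The equation gives $\log^+|y|\le\log^+|D^\nu y/y|+O(\log r)$ on $|z|=r$. By (N3) we get $[m(r,y)]=0$, and so $[N(r,y)]=1$. Every pole with $|z|$ large has order $\beta=\nu/(N-1)$ in $z-z(p)$. Hence the poles form a set of finite positive density, to which we apply Lemma \ref{lem:generic}.

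Put $t=s^e$ and write $\hat y=\sum_{\gamma\ge-\beta}c_\gamma t^\gamma$. The leading coefficient is algebraic over $k$. For $\gamma>-\beta$ the equation expresses $\chi(\gamma)c_\gamma$ as a polynomial in the preceding coefficients, where
\[
\chi(\gamma)=\gamma(\gamma-1)\cdots(\gamma-\nu+1)-(-1)^\nu(\beta+1)\cdots(\beta+\nu).
\]
For $-\beta<\gamma\le\nu-1$ the first product is smaller in absolute value than the second. For $\gamma>\nu-1$ it is positive and increasing. So $\chi$ has no root $\gamma>-\beta$ if $\nu$ is odd, and has only the root $\beta+\nu$ if $\nu$ is even. Accordingly $d=0$ or $d\le1$. The first assertion follows from Proposition \ref{prop:key}(1).

Now let $\nu=2$ and $N\ge4$, and suppose that $y$ has order two. Then $d=1$, the coefficient $h=c_{\beta+2}$ is transcendental over $k$, and $\si y$ is algebraic over $k(y,Dy)$. Give weight $1$ to $t$ and weight $-2\beta-2$ to $h$. The recursion shows that $\hat y=y_0+(\mbox{terms of weight}>-\beta)$, where
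\[
y_0=t^{-\beta}(c_{-\beta}+ht^{2\beta+2}+\cdots)
\]
has weight $-\beta$ and solves $d^2y_0/dt^2=ay_0^N$, with $a\in k$ treated as a constant. Put $H=(Dy)^2-2ay^{N+1}/(N+1)$. The part of $\iota(H)$ of lowest weight is the energy of $y_0$, which equals $ch$ for some $c\in K$. Here $c\ne0$, because $y_0$ is not a pure power of $t$.

There is a nontrivial polynomial relation over $k$ between $y$, $H$ and $\si y$. Take its part of lowest weight and then put $h=1$. We find that $y_0(s)$ and $y_0(\zeta s)$ are algebraically dependent over $K$. For the rest of the proof identify $K$ with $\C$ as an abstract field.

The series $y_0$ parametrizes a point at infinity of the hyperelliptic curve
\[
Z:\quad w^2=2ay^{N+1}/(N+1)+c,
\]
and $dt$ is the holomorphic form $\eta=dy/w$. Let $e_0$ be the denominator of $\beta$. Then $x=t^{1/e_0}$ is a local parameter of $Z$ at that point, and $s\mapsto\zeta s$ multiplies $x$ by a primitive $e_0$-th root of unity. We have just shown that this rotation is a branch of an irreducible algebraic correspondence from $Z$ to itself.

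The classes in $H^1(Z,\Q)$ whose two pull-backs to the normalized correspondence agree form a Hodge substructure $V$, and $\eta\in V^{1,0}$. Every form in $V^{1,0}$ is invariant under the rotation, so it vanishes at $x=0$ to order at least $e_0-1$. The holomorphic forms $y^j\eta$ vanish there to distinct orders, the largest being the order $e_0-1$ of $\eta$. Hence $V^{1,0}=\C\eta$, and the periods of $\eta$ form a lattice in $\C$. The automorphisms $y\mapsto\epsilon y$ with $\epsilon^{N+1}=1$ multiply this lattice by $\epsilon$. Therefore $N+1\in\{3,4,6\}$, that is, $N=5$.
\qed

\section{Polar Divisor}\label{sec:polar}

From now on $y$ has order two. Choose $u$ as in Theorem \ref{thm:main}, normalize densities by $T(r,u)$, and put $L=K\la u\ra$ and $\Lambda=\Lambda(u)$. For a divisorial valuation $v$ of $L$ over $K$, the {\sl pole order} of $D$ is
\[
P(v)=-\min\{v(Dg):v(g)\ge0\}.
\]
It is nonnegative since $Dz=1$. On a normal projective model $X$ of $L$ these numbers define the {\sl polar divisor} $P$.

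Let $X$ have quotient singularities. By a {\sl chart} we mean a smooth affine surface $U$ with a quasi-finite map $U\to X$ that is \'etale in codimension one, such that the pull-back of $P$ has an equation $h$. Charts cover $X$. On a chart, $\xi=hD$ is a derivation of $\O_U$. A point $q$ of $\{h=0\}$ is {\sl singular} if $\xi(\O_q)\subset\m_q$. There are finitely many such points, and at each of them $\xi$ induces a $K$-linear endomorphism of $\m_q/\m_q^2$, its {\sl linear part}.

\begin{lemma}\label{lem:model}
The field $L$ has a projective model $X$ with quotient singularities such that
\begin{enumerate}
\item $P$ is nef;
\item $P(v)\ge v(P)$ for every divisorial valuation $v$;
\item in every chart, the linear part at each singular point is not nilpotent.
\end{enumerate}
\end{lemma}

\proof
Spread a model of $L$ out to a complex projective threefold over a curve $B$ of positive genus. The derivation $D$ defines a rank one foliation $\mathcal F$ that is generically transverse to the fibers. Hence $K_{\mathcal F}$ is the sum of the pull-back of $K_B$ and an effective divisor, and its restriction to the generic fiber is the polar divisor.

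By McQuillan and Panazzolo \cite{MP}, a rank one foliation on a projective threefold has a model with quotient singularities on which it has canonical singularities. Since $K_{\mathcal F}$ is pseudo-effective, the minimal model theorem of McQuillan and of Cascini and Spicer \cite{CS} gives a $\Q$-factorial klt projective model on which $\mathcal F$ is canonical and $K_{\mathcal F}$ is nef. The map to $B$ is still a morphism, because $B$ has positive genus.

Let $X$ be the geometric generic fiber. It is a klt surface, so it has quotient singularities, and (1) holds. Assertion (2) says that the discrepancies of $\mathcal F$ are nonnegative. Canonical singularities remain canonical on charts \cite[\S2]{CS}, and a canonical singular point of a vector field has non-nilpotent linear part \cite{MP}. On the threefold the additional coordinate $z$ satisfies $\xi z=h$ and contributes only the eigenvalue zero. This gives (3).
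\qed

Fix such an $X$ and put $\tau(A)=[T_A]$. Then $\tau$ is nonnegative on effective divisors. It is positive on ample divisors, since $u\in K(X)$. Our aim is the following.

\begin{proposition}\label{prop:polar}
We have $\tau(P)=0$. Consequently $P^2=0$.
\end{proposition}

Take the field $k$ of \S\ref{sec:generic} so large that $X$ is defined over $k$ with function field $k\la u\ra$. The solution $u$ defines a holomorphic map from $\Sigma$ to the threefold.

\begin{lemma}\label{lem:count}
The set $S$ of points of $\Sigma$ that are mapped into the support of $P$ has density zero.
\end{lemma}

\proof
The density is finite by (N4). Suppose that it is positive. By Theorem \ref{thm:main} we may discard the ramification points and apply Lemma \ref{lem:generic} with $e=1$. Then $v=\ord_s\circ\,\iota$ is a valuation of $k\la u\ra$, trivial on $k$, whose ring is preserved by $D=\partial_s$. By Lemma \ref{lem:generic}(2), applied to affine coordinates at the center of $v$ and to a local equation of a multiple of $P$, we have $v(P)>0$.

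One of $u$ and $1/u$ lies in the valuation ring. The residues of its derivatives generate $k'$ over $k$. So the residue field is $k'$, which has transcendence degree at least one by Proposition \ref{prop:key}(1). Thus $v$ is divisorial, and its extensions to $L$ satisfy $P(v)=0<v(P)$. This contradicts Lemma \ref{lem:model}(2).
\qed

\begin{lemma}\label{lem:local}
For every $\varepsilon>0$ there are a finite set $G\subset\Lambda^\times$ and an effective $\Q$-divisor $A$ on $X$, with $\tau(A)<\varepsilon$, such that every real valuation $v$ of $\Lambda$ trivial on $K$ satisfies
\begin{equation}\label{eqn:local}
v(P)\le\max\{0,\,-v(Dg/g):g\in G\}+v(A).
\end{equation}
\end{lemma}

\proof
Cover $X$ by finitely many charts and embed their function fields in $\Lambda$. We shall take $G$ stable under $\mathrm{Gal}(\Lambda/L)$. After conjugating $v$, we may then assume that it has a center on a chart, lying on $\{h=0\}$. Note that $v(P)=v(h)$. Inequality (\ref{eqn:local}) holds as soon as $v(\xi g/g)\le0$ for some $g\in G$.

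Suppose that the center is not a singular point. Then $\xi x$ is a unit there for one of a fixed finite set of generators $x$ of $\O_U$. One of $x$ and $x+1$ is also a unit, and serves as $g$.

Let the center be a singular point $q$, with maximal ideal $\m$ and local coordinates $x,w$. If the linear part is invertible, then $\xi x$ and $\xi w$ generate $\m$. So $x$ or $w$ serves as $g$.

Otherwise we may assume that $\xi x\equiv\lambda x$ and $\xi w\equiv0$ modulo $\m^2$, with $\lambda\ne0$. There is a series $\varphi=\sum_{j\ge2}\varphi_jw^j$ over $K$ such that $\hat x=x-\varphi$ divides $\xi\hat x$. Indeed, when we put $x=\varphi$ in $\xi\hat x$, the coefficient of $w^j$ is $\lambda\varphi_j$ plus a polynomial in the $\varphi_i$ and $D\varphi_i$ with $i<j$. The quotient $\xi\hat x/\hat x$ is a unit, with value $\lambda$ at $q$. If $\varphi$ is algebraic, we pass to an \'etale neighborhood of $q$ and take $g=\hat x$.

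If $\varphi$ is not algebraic, the formal curve $\hat x=0$ is Zariski dense, and $h$ has a finite order $c$ along it. For $M>c$ let $x_M$ be the truncation of $\hat x$ modulo $\m^M$, and put it into $G$. We have $\xi x_M\equiv(\mbox{unit})\,x_M$ modulo $\m^M$. So $x_M$ serves as $g$ unless
\begin{equation}\label{eqn:close}
v(x_M)\ge Mv(\m).
\end{equation}
Fix an ample divisor $H$ on $X$. By counting dimensions, for some $l=O(\sqrt M)$ there is a divisor $A_q\in|lH|$ that vanishes to order at least $M$ along the formal curve. Its local equation lies in $(x_M)+\m^M$. Under (\ref{eqn:close}) we therefore have $v(A_q)\ge Mv(\m)$ and $v(h)=c\,v(\m)$, so that $v(P)\le(c/M)\,v(A_q)$. Let $A$ be the sum of the divisors $(c/M)A_q$ over the finitely many points $q$ of this kind. Then $\tau(A)=O(M^{-1/2})$, and we take $M$ large.
\qed

\noindent{\it Proof of Proposition \ref{prop:polar}}.
Take $G$ and $A$ as in Lemma \ref{lem:local}. Pass to a smooth model of $L(G)$ over $X$ on which the maximum in (\ref{eqn:local}) is given by a divisor $\Theta$, and its minimum with $P$ by a $\Q$-divisor $\Theta'$. Then $P\le\Theta'+A$. By (N3),
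\[
[m_{\Theta'}]\le[m_\Theta]\le\sum_{g\in G}[m(r,Dg/g)]=0 .
\]
At a point of ramification index $e$ over the $z$-plane, $Dg/g$ has a pole of order at most $e$. Moreover $\Theta'$ lies over the support of $P$. So $[N_{\Theta'}]=0$ by Lemma \ref{lem:count}. Thus $\tau(P)\le\tau(A)<\varepsilon$ for every $\varepsilon>0$.

A big divisor is $\Q$-linearly equivalent to an ample divisor plus an effective one, so $\tau$ is positive on it. Hence the nef divisor $P$ is not big, and $P^2=0$.
\qed

\begin{remark}\label{rem:one}
For a germ of order one, take for $X$ the smooth projective curve with function field $L$. There are no singular points, and the same proof gives $\tau(P)=0$, that is, $P=0$. By Theorem \ref{thm:descent} below, $X$ has genus at most one and $L$ is generated by a solution of (\ref{eqn:RW}) and its derivative. This recovers Malmquist's theorem in the local form that we need.
\end{remark}

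\section{Case-by-Case Study}\label{sec:case}

Since $P$ is nef and $P^2=0$, we have $P\cdot C=0$ for each component $C$ of $P$. The Iitaka dimension $\kappa(P)$ is $0$ or $1$. We shall establish the following table.
\begin{center}
\begin{tabular}{|l|c|}
\hline
polar divisor & type\\
\hline
$P=0$ & (a)\\
$\kappa(P)=1$ & (b)\\
$P\ne0$, $\kappa(P)=0$, $X$ irrational & (c)\\
$P\ne0$, $\kappa(P)=0$, $X$ rational & (d)\\
\hline
\end{tabular}
\end{center}

The first two lines rest on a descent theorem.

\begin{theorem}[\cite{Buium}]\label{thm:descent}
Let $V$ be a projective variety over an algebraically closed differential field with constants $\C$. If the derivation extends to a derivation $D$ of $\O_V$, then $V$ is defined over $\C$. Hence $D$ differs from the coefficientwise derivation by a global vector field on $V$.
\end{theorem}

If $V$ has positive dimension and its function field lies in $\A$, this vector field is nonzero, since $\A$ has no new constants. If moreover $V$ is a smooth curve, it has genus $0$ or $1$, and we obtain an equation (\ref{eqn:RW}).

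\begin{lemma}\label{lem:ab}
If $P=0$, then $y$ is of type {\rm (a)}. If $\kappa(P)=1$, then $y$ is of type {\rm (b)}.
\end{lemma}

\proof
If $P=0$, then $D$ preserves $\O_X$ by normality, and Theorem \ref{thm:descent} applies.

Let $\kappa(P)=1$. Since $P$ is nef and $P^2=0$, its Iitaka fibration is a morphism $X\to B$ onto a curve, and $P$ is vertical. For $g\in K(B)$ the function $Dg$ has no horizontal poles, so $Dg\in K(B)$. Thus $K(B)=K\la w_1\ra$ for a germ $w_1$ of order one. The derivation $D$ is regular on the generic fiber, and Theorem \ref{thm:descent} over $\Lambda(w_1)$ provides $w_2$. The assertion about $w_1$ is Remark \ref{rem:one}.
\qed

In the rest of the section we assume that $P\ne0$ and $\kappa(P)=0$. A curve is {\sl invariant} if, in the charts, its equation $f$ divides $\xi f$.

\begin{lemma}\label{lem:invariant}
Every component of $P$ is invariant.
\end{lemma}

\proof
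Suppose that a component $C$ is not invariant. Let $g$ be a local equation of a Cartier multiple of $C$. For $l$ sufficiently divisible, $(Dg/g)^l$ is a local section of $\O(l(P+C))$. Its restriction to $C$ is nonzero and independent of $g$. Hence $C^2=(P+C)\cdot C\ge0$. Since $P\cdot C=0$, it follows that $C^2=0$ and that $C$ meets no other component of $P$. The section therefore has no zeros. This means that in every chart $\xi f$ is a unit along $C=\{f=0\}$.

Let $a$ be the multiplicity of $C$ in $P$. Solving $\xi\vartheta=h$ by powers of $f$, we find a unique formal solution that vanishes on $C$, and it has the form $\vartheta=(\mbox{unit})f^{a+1}$. By uniqueness it descends to a function on the formal completion of $X$ along $C$, with divisor $C'=(a+1)C$. So $C'$ is Cartier and $\O(C')$ is trivial on that completion. The functions $1,\vartheta,\dots,\vartheta^{j-1}$ show that $h^0(\O_{jC'}(jC'))\ge j$. Hence $h^0(X,jC')\ge j-h^1(\O_X)$, contrary to $\kappa(P)=0$.
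\qed

\begin{lemma}\label{lem:surface}
The field $L$ has a smooth projective model $V$ with a nonzero effective nef $\Q$-divisor $Y=\sum m_iY_i$ such that
\begin{enumerate}
\item $Y\cdot Y_i=K_V\cdot Y_i=0$ for all $i$, $\kappa(Y)=0$, and no $(-1)$-curve is orthogonal to $Y$;
\item the curves $Y_i$ are invariant and are exactly the poles of $D$;
\item $V$ is birationally ruled, and $U=V-\bigcup Y_i$ satisfies $\O(U)=K$.
\end{enumerate}
\end{lemma}

\proof
Take a resolution $\pi:\wt X\to X$, minimal away from $P$, such that $\wt Y=\pi^*P$ has simple normal crossing support. Away from $P$, the local flow of $D$ on the threefold identifies germs of fibers, so it lifts to their minimal resolutions. Together with Lemma \ref{lem:model}(2), this shows that the polar divisor $\wt P$ on $\wt X$ has the same support as $\wt Y$.

Let $E$ be a component of $\wt Y$, with valuation $v$. Let $g$ be an equation of a multiple of $P$ at the center of $v$. By Lemma \ref{lem:invariant} the poles of $Dg/g$ on $X$ are bounded by $P$, so $v(Dg/g)\ge-v(P)\ge-P(v)$. If $E$ were not invariant, then $v(g)>0$ would give $v(Dg/g)=-P(v)-1$. Hence $E$ is invariant.

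The restrictions to $E$ of the derivations $\xi$ on $\wt X$ are $K$-linear, because $h$ vanishes on $E$. They define a nonzero section of $T_E\otimes\O(\wt P)$. It vanishes where $E$ meets the other components of $\wt Y$, since these are invariant too. By adjunction,
\[
(K_{\wt X}+\wt Y_{\mathrm{red}})\cdot E\le\wt P\cdot E .
\]
Multiply by the coefficient of $E$ in $\wt Y$ and add. Since $\wt Y$ is orthogonal to its components, we get $K_{\wt X}\cdot\wt Y\le0$. Strict inequality would give $\kappa(\wt Y)\ge1$ by Riemann--Roch. So $K_{\wt X}\cdot\wt Y=0$.

Contract successively the $(-1)$-curves orthogonal to $\wt Y$, obtaining $V$ and $Y$. By the Hodge index theorem, a curve $C$ orthogonal to $Y$ either has $C^2<0$ or is numerically proportional to $Y$. In both cases
\begin{equation}\label{eqn:Kpos}
K_V\cdot C\ge0 .
\end{equation}
As $K_V\cdot Y=0$, assertion (1) follows, and (2) is clear. The equality $\O(U)=K$ follows from $\kappa(Y)=0$.

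If $V$ were not ruled, then $K_V\cdot Y=0$ would force every $(-1)$-curve to be orthogonal to $Y$. So $V$ would be minimal, with $K_V$ nef and $K_V^2=0$. On such a surface a connected divisor satisfying the equalities in (1) is a rational multiple of a fiber of an elliptic fibration \cite{Mumford}. This contradicts $\kappa(Y)=0$.
\qed

\begin{lemma}\label{lem:c}
If $V$ is irrational, then $y$ is of type {\rm (c)}.
\end{lemma}

\proof
Let $V\to E$ be the ruling. Since $\kappa(Y)=0$, some $Y_i$ dominates $E$. By Lemma \ref{lem:surface}(1), $Y_i$ has arithmetic genus at most one. So $E$ is an elliptic curve $w^2=x(x-1)(x-\lambda)$ over $K$. The restriction of $\xi$ to $Y_i$ is a nonzero vector field, so it does not annihilate $x$. Hence $Dx$ has a pole along $Y_i$, and $Dx\notin K(E)$. As $K(E)$ is algebraically closed in $L$, the germ $x$ has order two and is equivalent to $y$.

Spread $U$ out over a curve. The integral $I=\int^xdx/w$ is locally holomorphic on the total space and is defined up to periods, and $D$ is holomorphic there. If $\lambda$ were constant, $DI=Dx/w$ would lie in $\O(U)=K$, which we have just excluded. So $\lambda\notin\C$. By the classical formula of Fuchs (see \cite{Manin}), $\mathcal LI$ is a rational function of $x$, $w$, $Dx$ and $D^2x$ over $K$. It is holomorphic on $U$, and so it belongs to $K$.
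\qed

For the last case we recall Sakai's classification.

\begin{theorem}[\cite{Sakai}; see also \cite{STT}]\label{thm:sakai}
Let $V$ be a smooth complex rational surface with $\kappa(-K_V)=0$. Suppose that $V$ has an anticanonical divisor $Y$ orthogonal to all its components. Let $U=V-Y$, and let $\omega$ be a two-form with divisor $-Y$. Then $\omega$ has a nonzero period on $U$, and $Y$ has the shape of one of Kodaira's fibers.
\begin{enumerate}
\item If $Y$ is of type $\mathrm I_m$ $(m\ge0)$, $\mathrm{II}$, $\mathrm{III}$ or $\mathrm{IV}$, then the periods of $\omega$, with a marking and up to a common factor, determine $V$.
\item If $Y$ is of type $\wt D_4,\dots,\wt D_8$, $\wt E_6$, $\wt E_7$ or $\wt E_8$, then $U$ is Okamoto's space of initial conditions of the corresponding Painlev\'e equation at some time $t$. The parameters of the equation are determined by the ratios of the periods. The Painlev\'e vector field is regular on the family of these spaces over the $t$-line.
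\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:d}
If $V$ is rational, then $y$ is of type {\rm (d)}.
\end{lemma}

\proof
On $V$, numerical and linear equivalence coincide. Since $\kappa(Y)=0$, an effective divisor numerically proportional to $Y$ is a multiple of $Y$. Rescale $Y$ to be integral and primitive. By Riemann--Roch there is $Z\in|K_V+Y|$. Its components are orthogonal to $Y$, so (\ref{eqn:Kpos}) gives $Z^2=K_V\cdot Z\ge0$. By the Hodge index theorem $Z$ is a multiple of $Y$, possibly zero, and so $K_V^2=0$. Riemann--Roch now gives a nonzero $Z'\in|-K_V|$, which is again a multiple of $Y$. From $Z+Z'\sim Y$ we obtain $Z'=Y$. Thus Theorem \ref{thm:sakai} applies to the very general member of the family obtained by spreading out $V$.

We next check that $U$ has no nonzero regular vector field; compare \cite{STT}. The contraction of such a field with $\omega$ is a one-form $\alpha$ with $d\alpha=c\,\omega$, where $c\in\O(U)=K$. Since $\omega$ has a nonzero period, $c=0$. The components of $Y$ are linearly independent in $\mathrm{Pic}(V)$, so the first de Rham cohomology of $U$ vanishes. Hence $\alpha$ is the differential of an element of $\O(U)$, and $\alpha=0$. It follows that $D$ is the only derivation of $\O_U$ that extends $d/dz$.

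The Lie derivative of $\omega$ along $D$ is regular on $U$, so it is a multiple of $\omega$ by an element of $K$. This Lie derivative computes the Gauss--Manin connection. Therefore the periods of $\omega$ are constant in $z$ up to a common factor.

In case (1) of Theorem \ref{thm:sakai} the family is then isotrivial, and $V$ is defined over $\C$. By uniqueness $D$ is the coefficientwise derivation, which is impossible because $L$ has no new constants.

In case (2) the very general fibers are spaces of initial conditions of one Painlev\'e equation with fixed parameters. The scheme of isomorphisms between the two families has countably many components, so one of them dominates the $z$-curve. Hence $U$ is, over $K$, the space of initial conditions at a time $t\in K$. By uniqueness $D$ equals $Dt$ times the Painlev\'e vector field, and $t\notin\C$ as before. So $L=K\la q(t(z))\ra$ for a solution $q$ of that equation.

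Suppose that the equation is Painlev\'e VI. Since $t$ is a nonconstant Puiseux series in $1/z$, the solution $q$ has finitely many branches near the point $t(\infty)$. By the Painlev\'e property it is meromorphic at that point, or else it is a finite branch solution around one of the fixed singular points. In the latter case it is an algebraic branch solution, by Iwasaki's theorem \cite{Iwasaki}. In both cases $L$, and hence $\Lambda(y)$, consists of algebraic branch germs. This contradicts the hypothesis on $y$.
\qed

Lemmas \ref{lem:ab}, \ref{lem:c} and \ref{lem:d} prove Theorem \ref{thm:two}.

It remains to deduce Corollary \ref{cor:global}. Suppose that all the germs of $y$ at the excluded points are algebraic branch germs. Then the coefficients of its minimal polynomial are rational, and $y$ is algebraic. Otherwise we move a point carrying some other germ to $\infty$, and apply Remark \ref{rem:one} or Theorem \ref{thm:two} there. In type (b) the germ $w_1$ is algebraic over $K\la y\ra$. So it is itself algebraic over the meromorphic functions on the complement of a finite set, and it is transcendental. Remark \ref{rem:one} applies to it at one of the excluded points. This completes the proof.

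\begin{thebibliography}{99}
\bibitem{Bost} J.-B.~Bost, {\it Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES {\bf 93} (2001), 161--221.
\bibitem{Buium} A.~Buium, {\it Differential Function Fields and Moduli of Algebraic Varieties}, Lecture Notes in Math. {\bf 1226}, Springer, 1986.
\bibitem{CDY} B.~Cadorel, Y.~Deng and K.~Yamanoi, {\it Hyperbolicity and fundamental groups of complex quasi-projective varieties (I)}, arXiv:2511.04405.
\bibitem{CS} P.~Cascini and C.~Spicer, {\it On the MMP for rank one foliations on threefolds}, arXiv:2012.11433.
\bibitem{Eremenko} A.~Eremenko, {\it Meromorphic solutions of algebraic differential equations}, Russian Math. Surveys {\bf 37}:4 (1982), 61--95.
\bibitem{FH} G.~Filipuk and R.~G.~Halburd, {\it Movable algebraic singularities of second-order ordinary differential equations}, J. Math. Phys. {\bf 50} (2009), 023509.
\bibitem{Guillot} A.~Guillot, {\it Meromorphic vector fields with single-valued solutions on complex surfaces}, Adv. Math. {\bf 354} (2019), 106742.
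\bibitem{GR} A.~Guillot and J.~Rebelo, {\it Semicomplete meromorphic vector fields on complex surfaces}, J. Reine Angew. Math. {\bf 667} (2012), 27--65.
\bibitem{Halburd} R.~Halburd, {\it Global branching of solutions to ODEs and integrability}, arXiv:2502.15103.
\bibitem{HK} R.~Halburd and T.~Kecker, {\it Local and global finite branching of solutions of ordinary differential equations}, Proceedings of the Workshop on Complex Analysis and its Applications to Differential and Functional Equations, Univ. Eastern Finland, 2014.
\bibitem{Iwasaki} K.~Iwasaki, {\it Finite branch solutions to Painlev\'e VI around a fixed singular point}, Adv. Math. {\bf 217} (2008), 1889--1934.
\bibitem{Kolchin} E.~R.~Kolchin, {\it Differential Algebra and Algebraic Groups}, Academic Press, 1973.
\bibitem{Mahler} K.~Mahler, {\it Lectures on Transcendental Numbers}, Lecture Notes in Math. {\bf 546}, Springer, 1976.
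\bibitem{Mal1} J.~Malmquist, {\it Sur les fonctions \`a un nombre fini de branches d\'efinies par les \'equations diff\'erentielles du premier ordre}, Acta Math. {\bf 36} (1913), 297--343.
\bibitem{Mal2} J.~Malmquist, {\it Sur les fonctions \`a un nombre fini de branches satisfaisant \`a une \'equation diff\'erentielle du premier ordre}, Acta Math. {\bf 74} (1941), 175--196.
\bibitem{Manin} Yu.~I.~Manin, {\it Sixth Painlev\'e equation, universal elliptic curve, and mirror of $\P^2$}, Amer. Math. Soc. Transl. (2) {\bf 186} (1998), 131--151.
\bibitem{McQuillan} M.~McQuillan, {\it Diophantine approximations and foliations}, Publ. Math. IH\'ES {\bf 87} (1998), 121--174.
\bibitem{MP} M.~McQuillan and D.~Panazzolo, {\it Almost \'etale resolution of foliations}, J. Differential Geom. {\bf 95} (2013), 279--319.
\bibitem{Mumford} D.~Mumford, {\it Enriques' classification of surfaces in char $p$: I}, in Global Analysis, Univ. Tokyo Press, 1969, 325--339.
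\bibitem{NW} J.~Noguchi and J.~Winkelmann, {\it Nevanlinna Theory in Several Complex Variables and Diophantine Approximation}, Springer, 2014.
\bibitem{STT} M.-H.~Saito, T.~Takebe and H.~Terajima, {\it Deformation of Okamoto--Painlev\'e pairs and Painlev\'e equations}, J. Algebraic Geom. {\bf 11} (2002), 311--362.
\bibitem{Sakai} H.~Sakai, {\it Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations}, Comm. Math. Phys. {\bf 220} (2001), 165--229.
\bibitem{Shimomura} S.~Shimomura, {\it Nonlinear differential equations of second Painlev\'e type with the quasi-Painlev\'e property along a rectifiable curve}, Tohoku Math. J. {\bf 60} (2008), 581--595.
\bibitem{Umemura} H.~Umemura, {\it Birational automorphism groups and differential equations}, Nagoya Math. J. {\bf 119} (1990), 1--80.
\end{thebibliography}
\end{document}
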